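\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\val}{\operatorname{val}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}

\title{Listing the $k$ Shortest Simple Paths of an Undirected Graph\\ in Output-Sensitive Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $k$ shortest simple paths between two vertices of an undirected graph with $n$ vertices, $m$ edges, and nonnegative edge lengths can be listed in order in $O(m\log n+L\log^2 n)$ time, where $L<kn$ is the total number of edges on these paths. Up to logarithmic factors, this is the time needed to read the graph and write the paths. The algorithm of Katoh, Ibaraki, and Mine from 1982 instead spends $\Omega(m)$ time on every path. Our main tool is a general procedure that uses a lazily expanded heap to shrink many subproblems simultaneously, without knowing how the best solutions are distributed among them. To apply it to paths, we prove that every undirected graph has a kernel with $O(k)$ edges that preserves its $k$ shortest simple paths. The same procedure finds the $k$ lightest perfect matchings of a general graph in $O(mn+kn^2\log n)$ time, improving the classical $O(kn^3)$ bound. All algorithms are deterministic.
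\end{abstract}

\section{Introduction}

The input to the \emph{$k$ shortest simple paths} problem is a graph $G$ with $n$ vertices, $m$ edges, and nonnegative edge lengths, together with two vertices $s$ and $t$. The task is to list the $k$ shortest $s$--$t$ paths that do not repeat a vertex. It is one of the oldest \emph{$k$-best enumeration} problems; see Eppstein's survey~\cite{EppSurvey}. We study two such problems: (i) the $k$ shortest simple paths in an undirected graph, and (ii) the $k$ lightest perfect matchings.

A list of good solutions is useful when the weights capture only part of what makes a solution desirable. A route planner may offer several routes and let the traveler choose, and a tracking system may keep several assignments of measurements to targets until more data arrives. In such applications a solution is often much smaller than the graph. We would therefore like to pay for the graph once, and afterwards pay only for the solutions that we report. For paths, this means a running time close to $m+L$, where $L$ is the total number of edges on the reported paths.

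\subparagraph{Relaxations of the path problem.}
If paths may repeat vertices, Eppstein's algorithm~\cite{Epp98} finds an implicit representation of the $k$ shortest ones in $O(m+n\log n+k)$ time, and writes them out in $O(L)$ additional time. If paths must be simple but lengths are ignored, Birmel\'e et al.~\cite{Birmele} list all $s$--$t$ paths of an undirected graph in $O(m+L)$ time. So the goal has been reached when either of the two requirements is dropped.

\subparagraph{Issues when paths are both short and simple.}
The algorithms of Yen~\cite{Yen} and Lawler~\cite{Lawler} partition the paths by their prefixes, and solve shortest path problems in the graph from which a prefix has been removed. This takes $O(kn(m+n\log n))$ time, also in directed graphs; Gotthilf and Lewenstein~\cite{GL} reduced the logarithmic term. For undirected graphs, Katoh, Ibaraki, and Mine~\cite{KIM} need only a constant number of shortest path trees per path, which gives $O(k(m+n\log n))$ time. Rizzi et al.~\cite{RSS} obtain the same time per path for listing all simple paths of bounded length. Logarithmic time per implicitly represented path is possible in graphs of bounded treewidth~\cite{EK}. For general undirected graphs it has, to our knowledge, remained open whether the $km$ term can be avoided. Faster shortest path algorithms do not remove it, since each of the $\Theta(k)$ subproblems is solved on essentially the entire graph.

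\subparagraph{Perfect matchings.}
Murty~\cite{Murty} gave the first algorithm for ranking assignments. Chegireddy and Hamacher~\cite{CH} find the $k$ lightest perfect matchings in $O(kn^3)$ time, which is the bound recorded in~\cite{EppSurvey}. Here too, each further solution costs as much as solving the original problem again.

\subparagraph{Selecting from many substructures.}
De Berg and Staals~\cite{dBS} met a related difficulty in $k$-nearest neighbor searching. Their sites are spread over $r$ structures, each of which reports its $k'$ nearest sites in $O(Q+k')$ time, and it is not known how many of the $k$ nearest sites each structure holds. They join the structures into one heap and run Frederickson's selection algorithm~\cite{Fred} on it. A batch of heap elements is constructed only once the last element of the preceding batch has been visited, and that batch pays for the construction. The query then takes $O(rQ+k)$ time rather than $O(rQ+rk)$.

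We use their lazily expanded heap and their charging argument. Our substructures have no fast query algorithm to begin with, so in our heap an expansion splits a substructure, and the outcome of the selection tells us which substructures can be made smaller. We also borrow the partitioning of solution spaces from~\cite{Murty,Yen,Lawler}, the removal of useless edges during enumeration from~\cite{Uno,Birmele}, and the scheme of repeatedly halving a batch size from selection in sorted matrices~\cite{FJ}. Our kernel for paths is analogous to Eppstein's reduction of the $k$ smallest spanning trees problem to a graph with $O(k)$ edges~\cite{Epp92}.

\subparagraph{Organization and Results.}
Section~\ref{sec:prelim} states the known results that we rely on. In Section~\ref{sec:general} we present the general procedure. It applies to any enumeration problem whose subproblems can be reduced to a small \emph{kernel} that retains their $q$ best solutions, and can be split in a suitable way.

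In Section~\ref{sec:paths} we construct such kernels for simple paths in undirected graphs. This yields our main result, an algorithm that lists the paths by increasing length in $O(m\log n+L\log^2 n)$ time, without knowing $k$ in advance. The amortized cost of a path is thus $O(\log^2 n)$ per edge, whatever the density of the graph. For explicit output this is optimal up to a factor $O(\log^2 n)$. When the graph is sparse and the paths have close to $n$ edges, the bound of~\cite{KIM} is itself within a logarithmic factor of the output size, and can be smaller than ours by a factor $O(\log n)$.

In Section~\ref{sec:matchings} we find the $k$ lightest perfect matchings in $O(mn+kn^2\log n)$ time. In particular, the $n/\log n$ best assignments take $O(n^3)$ time, the bound of the Hungarian method for a single one. We do not know whether $n^2$ per matching is close to optimal. We also leave open the case of directed paths, and whether implicitly represented paths can be found in polylogarithmic time each.

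\section{Preliminaries}\label{sec:prelim}

The input graph is simple, but the graphs that we derive from it may have parallel edges. Edge weights $w(e)$ are real numbers that we can add, subtract, and compare in constant time. We make no general position assumption. Solutions of equal weight may be reported in any order.

\subsection{Selection in a lazily expanded heap}

Frederickson's algorithm~\cite{Fred} finds the $B$ smallest nodes of a binary min-heap in $O(B)$ time, and it inspects a node only after inspecting its parent. The heap can thus be generated while the algorithm runs. We use this in the following form.

\begin{lemma}[Frederickson~\cite{Fred}; see also~\cite{dBS}]\label{lem:heap}
Consider a forest with $r$ roots, in which each node has at most three children that are generated on demand. Each node has a key in $\mathbb{R}\cup\{\infty\}$ that is at least the key of its parent. We can find a set of $B$ nodes with the smallest finite keys, or all nodes with finite keys if there are fewer, such that the set is closed under taking ancestors. This generates $O(r+B)$ nodes and takes $O(r+B)$ additional time.
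\end{lemma}

To obtain this form, join the roots by a binary tree of $O(r)$ dummy nodes with key $-\infty$, as in~\cite{dBS}, and increase $B$ by their number. Break ties by the order in which nodes are generated, so that a parent precedes its children. Make the heap binary by linking each node to its smallest child and its next larger sibling, and fill empty positions with nodes of key $\infty$.

\subsection{Shortest pairs of disjoint paths}

\begin{lemma}[Suurballe and Tarjan~\cite{ST}]\label{lem:ST}
Let $D$ be a directed graph with $O(\mu)$ vertices and arcs, nonnegative arc lengths, and a source $o$. In $O(\mu\log\mu)$ time we can compute, for all vertices $v\neq o$ together, the minimum total length of two arc-disjoint paths from $o$ to $v$. This length is $\infty$ if there are no two such paths.
\end{lemma}

The algorithm only adds, subtracts, and compares lengths. We may therefore use lexicographically ordered triples $(x_1,x_2,x_3)$ as lengths, which simulates the lengths $x_1+\varepsilon x_2+\varepsilon^2x_3$ for a sufficiently small $\varepsilon>0$.

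\subsection{Searches in weighted matching}\label{sub:edmonds}

The following facts are needed only in Section~\ref{sec:matchings}. Edmonds' algorithm~\cite{Edmonds} for minimum-weight perfect matching maintains a matching, a laminar family of odd vertex sets called \emph{blossoms}, and dual values $y(v)$ for the vertices and $z(Z)\geq0$ for the blossoms. Every edge $uv$ satisfies
\begin{equation}\label{eq:dual}
 w(uv)\ \geq\ y(u)+y(v)-\sum_{Z\ni u,v}z(Z),
\end{equation}
and is called \emph{tight} if equality holds. Matched edges are tight, and each blossom $Z$ is \emph{full}, meaning that it contains $\lfloor|Z|/2\rfloor$ matched edges. A \emph{search} grows an alternating tree from an unmatched root while preserving these conditions, and labels the vertices that it reaches \emph{outer} or \emph{inner}. If the root is the only unmatched vertex, the search ends without changing the matching, in a state with two properties.
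\begin{enumerate}
\item[(a)] For each outer vertex $v$ there is an even alternating path of tight edges from the root to $v$. Exchanging its matched and unmatched edges keeps every blossom full.
\item[(b)] If some matching covers all vertices except $v$, then $v$ is outer.
\end{enumerate}
Gabow~\cite{Gabow} implements a search, including the tracing of an alternating path, in $O(m+n\log n)$ time. A minimum-weight perfect matching, with its blossoms and dual values, is thus found in $O(n(m+n\log n))$ time.

\section{Shrinking multiple subproblems simultaneously}\label{sec:general}

Let $\F$ be a finite set of \emph{solutions}, each with a real \emph{weight} and a positive integer \emph{size}. Given an integer $W\geq1$, we want to find lightest solutions of total size at least $W$. We call $\G\subseteq\F$ a \emph{$W$-safe} subset of $\F$ if $\G=\F$, or if there is a threshold $\theta$ such that
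\begin{itemize}
\item every solution in $\F\setminus\G$ has weight at least $\theta$, and
\item the solutions in $\G$ of weight at most $\theta$ have total size at least $W$.
\end{itemize}
Suppose we take solutions from a $W$-safe set by increasing weight until their total size reaches $W$. Then no remaining solution of $\F$ is lighter than one that we took. If the set runs out first, it was all of $\F$.

An \emph{instance} represents a subset of $\F$ and has a nonnegative integer \emph{depth}. The input instance represents $\F$ and has depth $0$. We access instances through one operation. For an even $q\geq2$, a \emph{$q$-probe} of an instance $I$ returns a key $\kappa(I)\in\mathbb{R}\cup\{\infty\}$ and an instance called the \emph{$q$-kernel} of $I$. If the key is finite, it also returns at most three instances, the \emph{children} of $I$. We require the following.
\begin{enumerate}
\item[(P1)] The kernel represents a subset of the solutions of $I$, and all other solutions of $I$ have weight at least $\kappa(I)$. If $\kappa(I)$ is finite, the kernel contains $q$ solutions of weight at most $\kappa(I)$, called the \emph{witnesses}. For $q=2$ the kernel is a list of at most two solutions.
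\item[(P2)] If $\kappa(I)$ is finite, the children partition the solutions of $I$, and a $q$-probe of any child returns a key of at least $\kappa(I)$.
\item[(P3)] If $\kappa(I)$ is finite, the size of every solution of $I$ exceeds the depth of $I$. Moreover, each child either has a greater depth than $I$, or has the same depth and contains at most $q/2$ witnesses of $I$.
\end{enumerate}
For $q>2$ a probe need not construct its witnesses explicitly.

\begin{theorem}\label{thm:general}
Suppose that a $q$-probe of the input instance takes $T_0$ time for every $q$, and returns an infinite key whenever $q\geq N$, where $N\geq2$. Suppose also that a $q$-probe takes $T(q)$ time on any $2q$-kernel and on any of its descendants. Then we can compute a $W$-safe list of $O(W)$ solutions in time
\[
O\Big(T_0+W\sum_q \frac{T(q)}{q}\Big),
\]
where $q$ ranges over the powers of two between $2$ and $N$.
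\end{theorem}

\begin{proof}
We give the algorithm, prove that its output is safe, and then bound its cost.

\subparagraph{Algorithm.}
We maintain a collection of instances with disjoint solution sets. Let $q_0$ be the smallest power of two that is at least $\max\{4,\min\{W,N\}\}$. Initially the collection holds only the $q_0$-kernel of the input. We then perform one \emph{phase} for each of $q=q_0/2,q_0/4,\dots,2$.

In phase $q$, the current instances are the roots of a forest, whose keys and children are given by $q$-probes. By (P2) this forest is heap-ordered. Using Lemma~\ref{lem:heap}, we select a set $X$ of $B=\lceil4W/q\rceil$ nodes with the smallest finite keys, probing an instance only when it is generated. The \emph{frontier} consists of the nodes outside $X$ that are roots or have their parent in $X$. The frontier instances partition the solutions of the current collection. Their $q$-kernels form the new collection. After the last phase all kernels are lists, and we return their union.

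\subparagraph{Correctness.}
The next lemma shows that each selected node accounts for $\Omega(q)$ units of size among the solutions that we keep.

\begin{lemma}\label{lem:phase}
The solutions kept by a phase form a $W$-safe subset of the solutions present at its start.
\end{lemma}

\begin{proof}
If $|X|<B$, all frontier keys are infinite, and by (P1) no solution is lost. Otherwise, let $\theta$ be the largest key in $X$. All frontier keys are at least $\theta$, so every discarded solution has weight at least $\theta$.

Call a solution \emph{light} if its weight is at most $\theta$. A frontier instance can lose a light solution only if its key equals $\theta$, in which case it keeps $q$ light witnesses. Hence, any union of frontier instances that contains at least $q/2$ light solutions also keeps at least $q/2$ light solutions.

Let $X_d$ be the set of instances in $X$ of depth $d$. Each node has at most one parent, so at least half of the nodes in $X_d$ have at most one child in $X_d$. For such a node $I$, let $A(I)$ be the set of solutions of $I$, minus those of its child in $X_d$ if it has one. This set is a union of frontier instances. By (P3) it contains at least $q/2$ witnesses of $I$, and these are light because $\kappa(I)\leq\theta$. So at least $q/2$ light solutions of $A(I)$ are kept. By (P3) they all have size greater than $d$.

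For a fixed $d$, the sets $A(I)$ are pairwise disjoint. This is clear for two nodes of which neither is an ancestor of the other. Suppose that $I'$ is a proper descendant of $I$. Depths never decrease from parent to child, and $X$ is closed under ancestors, so the path from $I$ to $I'$ lies in $X_d$. All solutions of $I'$ then belong to the child that was excluded from $A(I)$.

We conclude that at least $q|X_d|/4$ of the kept light solutions have size greater than $d$. Summing over all $d\geq0$ shows that their total size is at least $q|X|/4\geq W$.
\end{proof}

The initial kernel is $W$-safe in $\F$. Indeed, if the key is infinite then nothing is lost, and otherwise $q_0<N$, so the kernel contains $q_0\geq W$ witnesses. It remains to check that safety is transitive. Let $\G$ be $W$-safe in $\F$ with threshold $\theta$, and let $\G'$ be $W$-safe in $\G$ with threshold $\theta'$. If $\theta'\leq\theta$, then $\theta'$ is a threshold for $\G'$ in $\F$. If $\theta'>\theta$, then $\G'$ contains all solutions of $\G$ of weight at most $\theta$, so $\theta$ is such a threshold. The cases $\G=\F$ and $\G'=\G$ are trivial.

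\subparagraph{Analysis of the running time.}
Every phase has $q\leq2W$, so $B=O(W/q)$. A phase increases the number of instances by at most $2B$. These increments grow geometrically, so there are $O(W/q)$ instances both before and after phase $q$. In particular, the final list has $O(W)$ solutions. By Lemma~\ref{lem:heap}, phase $q$ performs $O(W/q)$ probes, including those of the frontier. Each of them is on a $2q$-kernel or a descendant of one, and takes $T(q)$ time. Adding up the phases proves Theorem~\ref{thm:general}.
\end{proof}

\section{An output-sensitive algorithm for simple paths}\label{sec:paths}

We now let $\F$ be the set of simple $s$--$t$ paths in a connected undirected graph $G$, with $s\neq t$. The weight of a path is its length, and its size is its number of edges. We prove the following result.

\begin{theorem}\label{thm:paths}
Let $G$ be a connected undirected graph with $n$ vertices, $m$ edges, and nonnegative edge lengths. There is a deterministic algorithm that lists the simple $s$--$t$ paths of $G$ in order of nondecreasing length. Once it has reported paths with $L$ edges in total, it reports the next path, or that there is none, within $O(m\log n+L\log^2n)$ time from the start of the computation.
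\end{theorem}

Section~\ref{sub:kernel} constructs the kernel. Section~\ref{sub:probe} extends this construction to a probe, and Section~\ref{sub:order} proves the theorem.

\subsection{A kernel for simple paths}\label{sub:kernel}

Let $H$ be a connected undirected multigraph with $\mu$ edges, no loops, and two distinct vertices $a$ and $t$. Throughout this subsection, a \emph{route} is a simple $a$--$t$ path in $H$. Fix a shortest path tree $\T$ rooted at $t$. As in~\cite{Epp98}, we call the edges outside $\T$ \emph{sidetracks}.

Number the edges incident to $a$ as $1,2,\dots$. The \emph{refined length} of an edge $e$ is the triple $(w(e),\sigma(e),i(e))$. Here $\sigma(e)$ is $1$ for a sidetrack and $0$ for a tree edge, and $i(e)$ is the number of $e$ if $e$ is incident to $a$ and $0$ otherwise. We add triples coordinatewise and compare them lexicographically. The refined length of a route thus consists of its length, its number of sidetracks, and the number of its first edge.

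For a sidetrack $f$, let $\val(f)$ be the smallest refined length of a route that contains $f$, and let $P_f$ be a route that attains it. If no route contains $f$, then $\val(f)=\infty$.

\begin{lemma}\label{lem:values}
The values of all sidetracks can be computed in $O(\mu\log\mu)$ time.
\end{lemma}

\begin{proof}
We build a directed graph. Each vertex $v$ of $H$ becomes an arc $v^-\to v^+$ of length zero. Each edge $uv$ becomes two arcs $u^+\to v^-$ and $v^+\to u^-$, both with the refined length of $uv$. We add a source $o$ with arcs of length zero to $a^-$ and $t^-$. For each sidetrack $f=uv$ we add a sink $x_f$, with arcs of length zero from $u^+$ and $v^+$. Parallel arcs can be removed by subdivision.

Two arc-disjoint paths from $o$ to $x_f$ correspond to two vertex-disjoint paths in $H$ that join $\{a,t\}$ to $\{u,v\}$. As $H$ is undirected, these form a route together with $f$. Conversely, removing $f$ from a route that contains it leaves two such paths. So $\val(f)$ is the refined length of $f$ plus the value that Lemma~\ref{lem:ST} computes for $x_f$.
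\end{proof}

The route $P_f$ may use many sidetracks. The central observation is that all the others have a smaller value than $f$.

\begin{lemma}\label{lem:shortcut}
If $g\neq f$ is a sidetrack on $P_f$, then $\val(g)<\val(f)$.
\end{lemma}

\begin{proof}
Removing $f$ and $g$ cuts $P_f$ into three vertex-disjoint subpaths $P_1,P_2,P_3$, where $a\in P_1$ and $t\in P_3$. Follow $\T$ from any vertex of $P_2$ towards $t$. Let $v$ be the first vertex of this walk that lies in $P_1\cup P_3$, and let $u$ be the last vertex before $v$ that lies in $P_2$. The tree path $R$ from $u$ to $v$ has no interior vertex on $P_f$. It is part of a shortest path to $t$, so it is a shortest path between $u$ and $v$.

Replace the part of $P_f$ between $u$ and $v$ by $R$. If $v\in P_1$, we traverse $R$ from $v$ to $u$, which is possible because $H$ is undirected. The result is a route $P'$ that is no longer than $P_f$. The replaced part contains exactly one of $f$ and $g$, and $R$ contains no sidetrack. Hence $P'$ has fewer sidetracks than $P_f$, and thus a strictly smaller refined length, and it still contains one of $f$ and $g$. By the choice of $P_f$ it cannot contain $f$. So it contains $g$, and $\val(g)<\val(f)$.
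\end{proof}

Let $f_1,f_2,\dots$ be the sidetracks of finite value, sorted by value with ties broken arbitrarily. Let $\lambda_j$ be the length of $P_{f_j}$, that is, the first coordinate of $\val(f_j)$. We set $\lambda_j=\infty$ if $f_j$ does not exist. For an integer $q\geq2$, let $H_q$ consist of $\T$ and those of $f_1,\dots,f_{q-1}$ that exist.

\begin{lemma}\label{lem:kernel}
Every route that is not contained in $H_q$ has length at least $\lambda_{q-1}$. If $\lambda_{q-1}$ is finite, then the route in $\T$ and the routes $P_{f_1},\dots,P_{f_{q-1}}$ are $q$ distinct routes in $H_q$, each of length at most $\lambda_{q-1}$. Given the order of the sidetracks, we can compress $H_q$ in $O(\mu)$ time to a multigraph with $O(q)$ edges that has the same routes.
\end{lemma}

\begin{proof}
A route outside $H_q$ contains some $f_j$ with $j\geq q$, so its length is at least $\lambda_j\geq\lambda_{q-1}$. By Lemma~\ref{lem:shortcut}, $f_j$ is the sidetrack of largest index on $P_{f_j}$. The listed routes are therefore distinct and lie in $H_q$. The bound on their lengths holds because the route in $\T$ is a shortest one and the $\lambda_j$ are nondecreasing.

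To compress $H_q$, mark $a$, $t$, and the endpoints of its sidetracks. There are at most $2q$ marked vertices. Repeatedly delete unmarked leaves of $\T$, and then replace each maximal tree path whose interior vertices are unmarked and have degree two by one edge of the same length. This leaves $O(q)$ edges. The routes of the compressed graph correspond one-to-one to those of $H_q$, and have the same lengths.
\end{proof}

To obtain a heap order, we need a description of $\lambda_j$ that does not depend on $\T$. The \emph{cycle rank} of a graph is the dimension of its cycle space. For a connected graph it is the number of edges outside a spanning tree, and it cannot increase when we pass to a subgraph.

\begin{lemma}\label{lem:rank}
Let $U_\theta$ be the union of all routes of length at most $\theta$, where $\theta\in\mathbb{R}$. For every $j\geq1$, we have $\lambda_j\leq\theta$ if and only if $U_\theta$ has cycle rank at least $j$.
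\end{lemma}

\begin{proof}
The claim is clear if $U_\theta$ is empty. Let $u\neq t$ lie on a route $P$ of length at most $\theta$. Follow $\T$ from $u$ towards $t$ until it next meets $P$, at a vertex $v$. Replacing the part of $P$ between $u$ and $v$ by this tree path gives a route that is no longer than $P$. So $U_\theta$ contains the edge from $u$ to its parent in $\T$. It follows that the tree edges in $U_\theta$ form a spanning tree of $U_\theta$. Its cycle rank is thus its number of sidetracks, and these are exactly the $f_i$ with $\lambda_i\leq\theta$.
\end{proof}

\subsection{Probing a path instance}\label{sub:probe}

An instance is a pair $(\pi,H)$. The \emph{prefix} $\pi$ is a simple path in $G$ from $s$ to a vertex $a$. The multigraph $H$ contains $a$ and $t$, and each of its edges stands for a path in $G$ of the same length. Expanding all edges gives a subdivision of $H$ that is a subgraph of $G$ and meets $\pi$ only in $a$. The solutions of the instance are the paths that consist of $\pi$ followed by the expansion of a simple $a$--$t$ path in $H$. The input instance has $H=G$ and a prefix without edges.

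We store the prefix as a linked list that shares its nodes with earlier prefixes, together with its length. An edge that replaces two or more edges points to the ordered list of these edges. Thus a solution can be expanded in time proportional to its size, and no expansion is needed during a probe.

\begin{lemma}\label{lem:probe}
A $q$-probe of an instance with $\mu\geq2$ edges takes $O(\mu\log\mu)$ time. The kernel has $O(q)$ edges, and each child has at most $\mu$ edges.
\end{lemma}

\begin{proof}
If $a=t$, or if $a$ and $t$ are disconnected, there is at most one solution, and we return it as the kernel with key $\infty$. Otherwise we restrict $H$ to the component of $t$, and compute $\T$ and the sorted sidetracks by Dijkstra's algorithm and Lemma~\ref{lem:values}.

\subparagraph{Key and kernel.}
The key is $w(\pi)+\lambda_{q-1}$. The kernel has the same prefix and depth as the instance, and its graph is the compressed $H_q$. The witnesses are the $q$ routes of Lemma~\ref{lem:kernel}, each preceded by $\pi$. The graph $H_2$ has at most one cycle and hence at most two routes, which we list. This establishes (P1).

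\subparagraph{Children.}
Suppose the key is finite. The third coordinate of $\val(f_j)$ identifies the first edge of $P_{f_j}$, so we know through which edge each witness leaves $a$. Let $i$ be a median of these $q$ edge numbers. We form three children.
\begin{enumerate}
\item Delete the edges at $a$ whose number is at least $i$.
\item Delete the edges at $a$ whose number is at most $i$.
\item Append edge $i$ to $\pi$, delete $a$ from $H$, and increase the depth by one.
\end{enumerate}
The children partition the solutions according to the edge through which they leave $a$. The first two keep their depth, and each contains at most $q/2$ witnesses. The depth of an instance never exceeds the number of edges of its prefix. Since $a\neq t$, every solution has more edges than $\pi$. This establishes (P3).

\subparagraph{Heap order.}
By Lemma~\ref{lem:rank}, the key of an instance is at most $\theta$ exactly if the routes of its solutions of weight at most $\theta$ have a union of cycle rank at least $q-1$. For a child, this union is a subgraph of the corresponding union for its parent. So the key of the child is at least that of the parent, which completes (P2).
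\end{proof}

\subsection{Reporting the paths in order}\label{sub:order}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
By Lemma~\ref{lem:probe}, Theorem~\ref{thm:general} applies with $N=m+2$, $T_0=O(m\log n)$, and $T(q)=O(q\log q)$. For any $W$, it gives a $W$-safe list of $O(W)$ implicitly represented paths in $O(m\log n+W\log^2n)$ time.

\subparagraph{Rounds.}
We start with $W=\lceil m/\log n\rceil$ and double $W$ after each round. A round computes a $W$-safe list and stores it in a binary heap ordered by length. It then extracts and expands paths until their total size reaches $W$. If the heap becomes empty before that, the list contained all paths, and this round is the last. We keep the reported paths in a trie, and report an extracted path only if it is not yet in the trie.

By safety, every path that has not yet been extracted in a round is at least as long as all paths extracted in that round so far. A path that we report is therefore a shortest unreported path, even if different rounds break ties differently.

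\subparagraph{Running time.}
Suppose a round extracts $j$ paths. Their total size is less than $W+n$, so expanding them and searching the trie takes $O((W+n)\log n)$ time. The heap initially has $O(jn)$ elements, because either it is emptied or $W\leq jn$. The extractions thus take $O(j\log j+j\log n)$ time. At most $n^h$ simple $s$--$t$ paths have at most $h$ edges, so at least half of the extracted paths have more than $\log_n(j/2)$ edges. This gives $j\log j=O((W+n)\log n)$. As $W\geq m/\log n$, the entire round takes $O(W\log^2n)$ time.

A round with parameter $2W$ starts only when the paths reported so far have at least $W$ edges in total. If this total is $L$, the current parameter is hence at most $\max\{\lceil m/\log n\rceil,2L\}$. The costs of the rounds form a geometric series, whose sum is $O(m\log n+L\log^2n)$.
\end{proof}

\subsection{Applications}

Stopping the algorithm at the first path that is too long solves the bounded-length listing problem of~\cite{RSS}. With unit lengths, this lists the simple paths that have at most a given number of edges.

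\begin{corollary}\label{cor:bounded}
For any bound $\alpha$, all simple $s$--$t$ paths of length at most $\alpha$ in a connected undirected graph can be listed in $O(m\log n+L\log^2n)$ time, where $L$ is their total number of edges.
\end{corollary}

The kernel is also useful by itself when $k$ is small and the paths are long.

\begin{corollary}\label{cor:implicit}
The lengths of the $k$ shortest simple $s$--$t$ paths in a connected undirected graph can be computed in $O(m\log n+k^2\log k)$ time. Each of these paths can then be written out in time proportional to its number of edges.
\end{corollary}

\begin{proof}
Assume $k\geq2$, and apply Lemma~\ref{lem:kernel} to $G$ with $q=k$. The $k$ shortest routes of $H_k$ are $k$ shortest routes of $G$. The compressed graph has $O(k)$ edges, also after we subdivide parallel edges. The algorithm of Katoh, Ibaraki, and Mine~\cite{KIM} takes $O(k^2\log k)$ time on this graph.
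\end{proof}

\section{An algorithm for perfect matchings}\label{sec:matchings}

In this section $\F$ is the set of perfect matchings of a graph $G$ with arbitrary real weights. The graph need not be bipartite. Every solution has size $1$, an instance is a spanning subgraph $H$ of $G$, and all instances have depth $0$.

\begin{theorem}\label{thm:matchings}
The $k$ lightest perfect matchings of a graph with $n$ vertices and $m$ edges can be listed in order of weight in $O(mn+kn^2\log n)$ time.
\end{theorem}

For an edge $e$ of $H$, let $\val(e)$ now denote the minimum weight of a perfect matching of $H$ that contains $e$, or $\infty$ if there is none. We first compute these values, and then use them to implement a probe.

\subsection{The best matching through each edge}

It is known that optimal near-perfect matchings can be read from the dual values; see for example~\cite{CGS}. We include the short argument in the form that we need.

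\begin{lemma}\label{lem:matchvalues}
Let $H$ have $n$ vertices and $\mu$ edges. We can compute $\val(e)$ for all edges $e$ in $O(n(\mu+n\log n))$ time. Within the same bound we can construct, for all edges of finite value at one given vertex, perfect matchings that attain their values.
\end{lemma}

\begin{proof}
Compute a minimum-weight perfect matching $M$ with its blossoms and dual values, as in Section~\ref{sub:edmonds}. If there is none, all values are infinite. Otherwise we do the following for each vertex $u$, each time starting from this state.

Add a vertex $u'$ and an edge $u'u$ of weight zero, and set $y(u')=-y(u)$. Then \eqref{eq:dual} holds and $u'$ is the only unmatched vertex. Run a search from $u'$. In terms of the final dual values, let
\[
C=\sum_x y(x)-\sum_Z z(Z)\lfloor|Z|/2\rfloor .
\]
Summing \eqref{eq:dual} over a matching that covers all vertices except $v$ shows that its weight is at least $C-y(v)$. If $v$ is outer, property (a) gives such a matching in which all edges are tight and all blossoms are full, so it attains this bound. Taking $v=u'$ shows that $C=w(M)+y(u')$. If $v$ is not outer, there is no such matching by property (b).

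Now let $uv$ be an edge of $H$. The matchings that miss only $v$ are exactly those consisting of $u'u$ and a perfect matching of $H-u-v$. Hence $\val(uv)=w(uv)+C-y(v)$ if $v$ is outer, and $\val(uv)=\infty$ otherwise. We perform $n$ searches in total. The matchings for the edges at one vertex require tracing fewer than $n$ alternating paths.
\end{proof}

\subsection{Probing a matching instance}

\begin{proof}[Proof of Theorem~\ref{thm:matchings}]
We describe a $q$-probe of an instance $H$, and then apply Theorem~\ref{thm:general}.

\subparagraph{Key and kernel.}
For each vertex, take the $q$-th smallest value among its incident edges, or $\infty$ if it has fewer than $q$ edges. The key $\kappa$ is the minimum of these numbers. If $\kappa$ is finite, let $u$ be a vertex that attains it, and let $e_1,\dots,e_q$ be edges at $u$ with the smallest values. The witnesses are perfect matchings that attain $\val(e_1),\dots,\val(e_q)$. They have weight at most $\kappa$, and they are distinct because they use different edges at $u$.

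For $q>2$, the kernel consists of all edges of value less than $\kappa$ and the edges of the witnesses, if there are any. Every vertex has fewer than $q$ edges of the first kind and at most $q$ of the second, so the kernel has at most $qn$ edges. A perfect matching outside the kernel uses an edge of value at least $\kappa$, so its weight is at least $\kappa$.

For $q=2$, note that any two distinct perfect matchings use different edges at some vertex. If $\kappa$ is infinite, there is thus at most one perfect matching, and we list it. Otherwise $\kappa$ is the weight of the second lightest perfect matching. The smallest value at $u$ is the optimum weight, so the witnesses are two lightest perfect matchings, and we list those. This establishes (P1).

\subparagraph{Children.}
Partition the edges at $u$ into two sets that each contain $q/2$ of $e_1,\dots,e_q$. Each of the two children deletes one of these sets from $H$. A perfect matching has exactly one edge at $u$, so the children partition the solutions, and each contains $q/2$ witnesses. Deleting edges cannot decrease the value of a remaining edge, so it cannot decrease the key. This establishes (P2) and (P3).

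\subparagraph{Running time.}
Every vertex has fewer than $n$ edges, so we may take $N=n$. A $2q$-kernel and its descendants have at most $2qn$ edges. By Lemma~\ref{lem:matchvalues} we have $T_0=O(n(m+n\log n))$ and $T(q)=O(n^2(q+\log n))$. With $W=k$, Theorem~\ref{thm:general} gives a $k$-safe list of $O(k)$ matchings in time
\[
O\Big(mn+n^2\log n+kn^2\sum_q\Big(1+\frac{\log n}{q}\Big)\Big)=O(mn+kn^2\log n).
\]
We sort the list and report its first $k$ entries. There are at most $n^n$ perfect matchings, so sorting takes $O(kn\log n)$ time.
\end{proof}

We close by collecting the bounds of Sections~\ref{sec:paths} and~\ref{sec:matchings}.

\begin{theorem}
In a connected undirected graph with $n$ vertices and $m$ edges, the following can be computed deterministically in the stated time. For the path problems, edge lengths are nonnegative and $L$ is the total number of edges on the reported paths.
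\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ll}
Output & Time\\
\midrule
The $k$ shortest simple $s$--$t$ paths & $O(m\log n+L\log^2n)$\\
All simple $s$--$t$ paths of length at most $\alpha$ & $O(m\log n+L\log^2n)$\\
The lengths of the $k$ shortest simple $s$--$t$ paths & $O(m\log n+k^2\log k)$\\
The $k$ lightest perfect matchings & $O(mn+kn^2\log n)$
\end{tabular}
\end{center}
\end{theorem}

\end{document}
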